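\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[left=2.8cm,right=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^N}
\newcommand{\Y}{\mathscr Y}
\newcommand{\Oo}{\mathscr O}
\newcommand{\D}{\mathscr D}
\newcommand{\Nn}{\mathscr N}
\newcommand{\Ha}{\mathcal H}
\newcommand{\e}{\mathsf e}
\newcommand{\m}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\weak}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
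\DeclareMathOperator{\dist}{dist}

\title[Fractional Allen--Cahn energies and Brakke flows]{Sharp-interface asymptotics of fractional Allen--Cahn energies for $s>1/2$ and convergence of their gradient flows to integral Brakke flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gagliardo seminorm of order $s\in(\frac12,1)$, perturbed by a double-well potential, as the interaction length tends to zero. In every dimension, and for all initial data with values between the wells and bounded energy, we prove that the $L^2$-gradient flows on the torus subconverge, for all times, to an integral Brakke flow. Critical points subconverge to stationary integral varifolds. The role of Modica's inequality is taken by a new positivity property of the averaged stress tensor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

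Many nonlocal energies become local when the range of the interaction shrinks. For minimizers, this transition is well described by $\Gamma$-convergence. Much less is known about critical points and gradient flows, which $\Gamma$-convergence alone does not control.

The basic example is the Gagliardo seminorm. Its limit as $s\to1^-$ was found in \cite{BBM}, and the convergence of its gradient flows was proved in \cite{CDKNP}. Kubin, Pagliari and Tribuzio \cite{KPT} carried both the static and the dynamic analysis to second order. The dynamic results rest on the fact that the energies are $\lambda$-convex, with $\lambda$ independent of the small parameter.

In this paper we treat the model case in which uniform convexity is lost and the limit evolution is geometric. For $s\in(\frac12,1)$, $N\ge2$ and a double-well potential $W$, we consider on the flat torus
\begin{equation}\label{eq:energy}
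E_\eps(u):=\frac{\eps^{2s-1}}4\int_{\T}\int_{\R^N}|u(x+z)-u(x)|^2K(z)\de z\de x+\frac1\eps\int_{\T}W(u)\de x,
\end{equation}
where $K(z)=C(N,s)|z|^{-N-2s}$ is the kernel of $(-\Delta)^s$. Its $L^2$-gradient flow, on the natural time scale, is the \emph{fractional Allen--Cahn equation}
\begin{equation}\label{eq:flow}
\eps^2\partial_tu+\eps^{2s}(-\Delta)^su+W'(u)=0 .
\end{equation}
As $\eps\to0$, energies of this type $\Gamma$-converge to a multiple $\sigma$ of the classical perimeter \cite{SV}. One therefore expects motion by mean curvature.

Our first result (Theorem \ref{thm:static}) is static. If the energies and their slopes are bounded, the energy densities subconverge to $\sigma$ times an integral varifold with mean curvature in $L^2$. In particular, critical points of bounded energy give rise to \emph{stationary integral varifolds}, with no minimality or stability assumption.

Our second result (Theorem \ref{thm:flow}) concerns \eqref{eq:flow}. For arbitrary initial data with values in $[-1,1]$ and bounded energy, the energy densities subconverge at all times to measures $\mu_t$ such that $\mu_t/\sigma$ is integral for a.e.\ $t$ and
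\[
\frac{\mathrm d}{\mathrm dt}\int\zeta\de\mu_t\le\m\int\big(H\cdot\nabla\zeta-\zeta|H|^2\big)\de\mu_t\qquad\text{for all }\zeta\ge0,
\]
with an explicit mobility $\m$. Thus the limit is an \emph{integral Brakke flow} \cite{Bra}. Moreover, the limit phases are transported with velocity $\m H$. We assume neither well-prepared data nor convergence of the energies to the perimeter.

For $s=1$ these are the theorems of Hutchinson and Tonegawa \cite{HT} and of Ilmanen \cite{Ilm}, completed in \cite{Son,Ton}; see also \cite{RS}. Their proofs start from Modica's inequality \cite{Mod}, which yields a monotonicity formula with exponent $N-1$. For $(-\Delta)^s$, a Modica-type inequality is available on the line \cite{CS1}, while the monotonicity formula of \cite{CC} has exponent $N-2s$. We use neither. We prove instead that the stress tensor, averaged against any translation-invariant measure of finite energy on the set of entire solutions, is nonnegative, and is degenerate only for parallel planar layers (Theorem \ref{thm:stress}). This implies that the stress is uniformly elliptic wherever the energy density is small. The lower density bound then follows from Serre's compensated integrability \cite{Ser} by an iteration over scales.

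Several other sharp-interface results for fractional equations are known. For $s<\frac12$, critical points converge to stationary nonlocal minimal surfaces \cite{MSW}, and fronts move by fractional mean curvature, see \cite{HP} and the references therein. A viscosity approach to front propagation, which includes our range of $s$, was proposed in \cite{IS} under assumptions on the correctors; see \cite{PV} for $s=\frac12$. That approach locates the pure phases but does not describe the energy. Brakke flows have recently been obtained from other approximations in \cite{LT,DS}. To our knowledge, convergence to varifolds was open for every $s\in(\frac12,1)$, even for critical points. We do not treat $s=\frac12$, where the scaling is different.

We borrow the following ideas. Measures on microscopic patterns go back to \cite{AM}. The remainder in the proof of Theorem \ref{thm:stress} is the rate of change of the energy under continuous Steiner symmetrization, a tool applied to critical points in \cite{Bro,CHVY}. The monotone case of that theorem adapts the Liouville argument used in \cite{AC}. For integrality we use Allard's strong constancy argument \cite{All86}, see also \cite{DDG}. The transport of the phases is derived as in \cite{MR,ST}.

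Section \ref{sec:prel} collects known results and basic estimates. Section \ref{sec:main} contains the static theorem, and Section \ref{sec:flows} deals with the gradient flows.

\medskip
\noindent\textbf{Notation.} Functions on $\T=\R^N/\mathbb Z^N$ are identified with periodic functions. We write $x=(x',x_N)$. Open balls of $\R^N$ are denoted by $B(x,r)$, and $B'_r$ is the centred ball of $\R^{N-1}$. The divergence of a matrix field is taken row by row. We set
\[
L:=(-\Delta)^s,\qquad \gamma:=2s-1,\qquad p:=\tfrac N{N-1}.
\]
Constants $c,C>0$ may change from line to line and never depend on $\eps$.

\section{The fractional Allen--Cahn energies}\label{sec:prel}

Throughout, $W\in C^\infty(\R)$ satisfies $W>0$ in $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)>0$. We fix $a_0\in(0,1)$ and $\kappa>0$ such that $W''(a)\ge\kappa$ for $a_0\le|a|\le1$.

\subsection{Known results}

\begin{theorem}[\cite{CS2,PSV}]\label{thm:layer}
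There is a unique increasing solution $q:\R\to(-1,1)$ of $(-\partial^2)^sq+W'(q)=0$ with $q(0)=0$ and $q(\pm\infty)=\pm1$. It satisfies $q'>0$.
\end{theorem}

We call \emph{layers} the solutions $q_{\nu,a}(x):=q(x\cdot\nu+a)$, where $|\nu|=1$ and $a\in\R$.

\begin{theorem}[\cite{Ser}]\label{thm:serre}
Let $\mu\ge0$ be a Radon measure on $\R^N$, and let $A$ be a bounded, compactly supported field of nonnegative symmetric matrices such that $\dv(A\mu)$ is a finite measure. Then $(\det A)^{1/N}\mu$ has a density in $L^p(\R^N)$, of norm at most $C(N)|\dv(A\mu)|(\R^N)$.
\end{theorem}

In \cite{Ser} the tensor is a function. The version above follows by mollification, because $\det^{1/N}$ is concave and one-homogeneous.

\begin{theorem}[{\cite[5.5]{All72}}]\label{thm:allard}
Let $\mu\ge0$ be a Radon measure and $\nu$ a unit vector field such that $\dv((\Id-\nu\otimes\nu)\mu)$ is a Radon measure. Assume that $\limsup_{r\to0}r^{1-N}\mu(B(x,r))>0$ for $\mu$-a.e.\ $x$. Then $\mu=\theta\Ha^{N-1}\llcorner\Gamma$ for a countably rectifiable set $\Gamma$ with normal $\nu$.
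\end{theorem}

If $\dv((\Id-\nu\otimes\nu)\mu)=H\mu$, we call $H$ the \emph{mean curvature} of $\mu$.

We also use some standard facts on \eqref{eq:flow} in $\R^N$. For data with values in $[-1,1]$ there is a unique bounded solution. It takes values in $[-1,1]$ and is smooth for $t>0$. The gradient of the fractional heat kernel has $L^1$ norm $Ct^{-1/(2s)}$, which is integrable at $0$. Hence scaling, Duhamel's formula and induction give constants $C_j=C_j(N,s,W)$ such that
\begin{equation}\label{eq:reg}
\eps^j|\nabla^ju(t,x)|\le C_j\qquad\text{for }t\ge\eps^2,\ j\ge1 .
\end{equation}
For periodic data of finite energy, $u\in C([0,\infty);H^s(\T))$ and
\begin{equation}\label{eq:diss}
E_\eps(u(t))+\int_0^t\D_\eps(u(\tau))\de\tau=E_\eps(u(0)),\qquad\D_\eps(u):=\frac1{\eps^3}\int_{\T}|\eps^{2s}Lu+W'(u)|^2\de x .
\end{equation}

\subsection{Energy density, stress tensor and tails}

Let $\Y$ be the set of smooth $v:\R^N\to[-1,1]$ with $|\nabla^jv|\le C_j$ for all $j\ge1$. With the topology of locally uniform convergence it is a compact metrizable space. It contains all solutions of $Lv+W'(v)=0$ with values in $[-1,1]$.

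When $v$ is fixed, we identify a function $F$ on $\Y$ with the function $x\mapsto F(v(x+\cdot))$ on $\R^N$. If $u(\eps\,\cdot)\in\Y$, we put
\[
F_\eps(x):=\eps^{-1}F\big(u(x+\eps\,\cdot)\big).
\]
Since $\min\{|z|,|z|^2\}K$ is integrable, the following functions are continuous on $\Y$:
\begin{gather*}
\e(v):=\frac14\int|v(z)-v(0)|^2K(z)\de z+W(v(0)),\qquad g(v):=Lv(0)+W'(v(0)),\\
M_{ij}(v):=\frac12\int\!\!\int_0^1\partial_iv(-\tau z)\big(v(z-\tau z)-v(-\tau z)\big)z_jK(z)\de\tau\de z,\qquad S:=\e\,\Id-M .
\end{gather*}
Thus $\e_\eps$ is the density of \eqref{eq:energy}, and $\e$ vanishes only at the constants $\pm1$. We call $S$ the \emph{stress tensor}. Integrating in $\tau$, we find
\[
(\dv M)_i(x)=\frac12\,\mathrm{p.v.}\!\int\big(v(x+z)-v(x)\big)\big(\partial_iv(x+z)+\partial_iv(x)\big)K(z)\de z .
\]
Subtracting this from $\partial_i\e$ gives
\begin{equation}\label{eq:div}
\dv S=g\nabla v,\qquad\text{that is,}\qquad\dv S_\eps=\eps^{-1}\big(\eps^{2s}Lu+W'(u)\big)\nabla u .
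\end{equation}

Let $\chi$ be the characteristic function of $\{|v|<a_0\}$, so that $\chi\le C\e$. Let $b:=|g|+|\nabla g|+|\nabla^2g|$, and set
\[
\mathcal A\phi(x):=\int\!\!\int_{-1}^1\phi(x+\tau z)\min\{|z|,|z|^2\}K(z)\de\tau\de z .
\]

\begin{lemma}[tails]\label{lem:tail}
There is a rotation-invariant measure $\omega\ge0$ on $\R^N$, with $\omega(\{|z|\ge R\})\le C(1+R)^{-\gamma}$ for all $R\ge0$, such that for every $v\in\Y$
\[
|g|+|\nabla v|+\e+|M|+\mathcal A\e\le\omega*(\chi+b).
\]
\end{lemma}

\begin{proof}
The class of measures with such a tail bound is closed under sums and convolutions. It contains $\delta_0$, the kernel of $\mathcal A$, and the kernel $G\ge0$ of $(L+\kappa)^{-1}$.

Let $V:=\max\{W''(v),\kappa\}$. Differentiating $Lv+W'(v)=g$ once and twice, we get
\[
|(L+V)\partial_iv|\le C(\chi+b),\qquad|(L+V)\partial_{ij}v|\le C(\chi+b+|\nabla v|).
\]
By the maximum principle, $|\phi|\le G*|(L+V)\phi|$ for smooth $\phi$ that are bounded together with their derivatives. This gives the required bound for $|\nabla v|$, and the same bound for $|\nabla^2v|$. By Taylor's formula,
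\[
\e-W(v)+|M|+|Lv|\le C\mathcal A\big(|\nabla v|+|\nabla^2v|\big).
\]
Finally, $W(v)\le C(\chi+|W'(v)|)\le C(\chi+|g|+|Lv|)$.
\end{proof}

For $R\ge0$ we define
\[
B^R:=\omega*b+(\omega\llcorner\{|z|\ge R\})*\chi,\qquad\Oo_R:=\{v\in\Y:|v|>a_0\text{ on }\overline{B(0,R)}\}.
\]
The set $\Oo_R$ is an open neighbourhood of $\{\pm1\}$, and $B^0=B^R$ on it. We say that $F$ is \emph{dominated} if it is continuous on $\Y$ and $|F|\le CB^0$.

If $u$ is periodic and $u(\eps\,\cdot)\in\Y$, then
\begin{equation}\label{eq:global}
\int_{\T}B^R_\eps\le C(1+R)^{-\gamma}E_\eps(u)+C\eps^{1/4}(1+\D_\eps(u)),\qquad\int_{\T}|\dv S_\eps|\le C\Big(\D_\eps(u)\int_{\T}B^0_\eps\Big)^{1/2}.
\end{equation}
Indeed, $f:=\eps^{2s}Lu+W'(u)$ satisfies $\|f\|_2^2=\eps^3\D_\eps$ and $|f|+\eps^{12}|\nabla^{12}f|\le C$. By interpolation, $\eps^j\|\nabla^jf\|_2\le C\|f\|_2^{5/6}$ for $j\le2$. Hence $\int b_\eps\le C\eps^{1/4}\D_\eps^{5/12}$, which gives the first estimate. The second follows from \eqref{eq:div}, since $|\nabla v|^2$ is dominated.

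For a layer, $b=0$ and $\chi$ is supported in a slab. Thus $a\mapsto F(q_{\nu,a})$ is integrable when $F$ is dominated, and we may define
\[
\sigma:=\int_\R\e(q_{\nu,a})\de a,\qquad\m:=\frac{\sigma}{\int_\R(q')^2},\qquad\overline F(\nu):=\frac1\sigma\int_\R F(q_{\nu,a})\de a .
\]
By symmetry, $M(q_{\nu,a})$ is a multiple of $\nu\otimes\nu$. By \eqref{eq:div}, the integrable function $a\mapsto\nu\cdot S(q_{\nu,a})\nu$ is constant, hence zero. Therefore
\begin{equation}\label{eq:layerstress}
S(q_{\nu,a})=\e(q_{\nu,a})\,(\Id-\nu\otimes\nu).
\end{equation}

\section{The static limit result}\label{sec:main}

Before stating the convergence theorem, we study the objects that describe a sequence at the scale $\eps$.

\subsection{The candidate microscopic limits}

A \emph{pattern} is a translation-invariant Borel measure $P$ on $\Y\setminus\{\pm1\}$ that is concentrated on solutions of $Lv+W'(v)=0$ and satisfies $\int\e\de P<\infty$. It is $\sigma$-finite, but in general not finite. We write $\av F:=\int F\de P$. Inside the brackets, functions are evaluated at the origin unless an argument is shown.

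By invariance, $\av{|F|}\le C\av\chi\le C\av\e$ for dominated $F$. In particular $\av{|\nabla v|}<\infty$, so that $D(z):=\av{|v(z)-v(0)|^2}\le C\min\{|z|,|z|^2\}$. By invariance again,
\[
\av{M_{ij}}=\frac14\int z_jK\,\partial_iD\de z=-\frac14\int\partial_i(z_jK)\,D\de z .
\]
Hence the matrix $\av S$ is symmetric.

\subsection{Characterization of the layers via the stress tensor}

The next result is our substitute for Modica's inequality.

\begin{theorem}\label{thm:stress}
For every pattern $P$ and every unit vector $\nu$ we have $\nu\cdot\av S\nu\ge0$. Equality holds if and only if $P$ is concentrated on the layers $q_{\pm\nu,a}$, $a\in\R$.
\end{theorem}

\begin{proof}
Let $\nu=e_N$ and write $v':=\partial_Nv$. We split $P$ into three patterns, according to whether $v'$ vanishes identically, is nonzero with constant sign, or changes sign. It is enough to treat each of them separately. In the first case $M_{NN}=0$, so $S_{NN}=\e>0$.

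Let $K_l:=\min\{K,l\}$, and let $L_l$ be the operator with kernel $K_l$. As $l\to\infty$, we have $L_lv\to Lv$ and $L_l\nabla v\to L\nabla v$, uniformly on $\Y$.

\emph{Step 1: monotone solutions.} Suppose that $v'\not\equiv0$ has constant sign for $P$-a.e.\ $v$. Fix $\xi\in\R^N$. The functions $\phi:=|v'|$ and $\psi:=\xi\cdot\nabla v$ lie in the kernel of $L+W''(v)$, and $\phi>0$ by the strong maximum principle. By invariance, $\av{\phi L_l|\psi|}=\av{|\psi|L_l\phi}$. Hence
\[
\Av{\phi\int\big(|\psi(z)|-\psi(z)\sgn\psi(0)\big)K_l(z)\de z}=\av{\phi\,(\sgn\psi)L_l\psi-|\psi|L_l\phi}\longrightarrow0 .
\]
The integrand on the left is nonnegative and increases with $l$. So $\psi$ does not change sign, for $P$-a.e.\ $v$. This holds simultaneously for a dense set of $\xi$, and then for all $\xi$. It follows that $\nabla v$ has a constant direction $\nu_v$. Moreover,
\[
\Av{\phi\int_\R W(v(te_N))\de t}=\Av{W(v)\int_\R\phi(-te_N)\de t}\le2\av\e<\infty,
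\]
so the limits of $v$ are $\pm1$. By Theorem \ref{thm:layer}, $v$ is a layer. By \eqref{eq:layerstress}, $S_{NN}=\e\,(1-(\nu_v\cdot e_N)^2)$, and the claim follows in this case.

From now on, $P\ne0$ and $v'$ changes sign for $P$-a.e.\ $v$. We must prove that $\av{S_{NN}}>0$.

\emph{Step 2: a lower bound for the energy.} If $v'(x)\ne0$, consider the component of $\{v<v(x)\}$ in the line $x+\R e_N$ that has $x$ as an endpoint. Let $2r(x)\in(0,\infty]$ be its length. Define
\[
w_t(x):=\max_{|\tau|\le t}v(x+\tau e_N).
\]
This function is Lipschitz in $(t,x)$. Almost everywhere, it increases in $t$ only if the maximum is attained at one endpoint and nowhere else. Thus
\[
\partial_tw_t(x)=\sum_\pm\big((v')^\pm\mathbf 1_{\{r>t\}}\big)(x\pm te_N)\qquad\text{for a.e.\ }(t,x),
\]
where $(v')^\pm$ are the positive and negative parts. In particular $\av{|\partial_tw_t|}\le\av{|v'|}<\infty$. By Fubini's theorem and invariance, the function
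\[
\mathcal E_l(t):=\av{W(w_t)}+\frac14\int\av{|w_t(z)-w_t(0)|^2}K_l(z)\de z
\]
is Lipschitz, with $\mathcal E_l'(t)=\av{\partial_tw_t\,(L_lw_t+W'(w_t))}$. Where the term with sign $\pm$ in $\partial_tw_t(x)$ is nonzero, we have $w_t(x)=v(y)$ with $y=x\pm te_N$. Therefore
\[
\big(L_lw_t+W'(w_t)\big)(x)=\big(L_lv+W'(v)\big)(y)-\int\big(w_t(y+z\mp te_N)-v(y+z)\big)K_l(z)\de z .
\]
The first term on the right tends to zero uniformly as $l\to\infty$. We integrate $\mathcal E_l'$ over $(0,T)$ and use $\mathcal E_l(T)\ge0$ and $\mathcal E_l(0)\le\av\e$. Letting $l\to\infty$ and then $T\to\infty$, we obtain
\begin{equation}\label{eq:lower}
\av\e\ge\sum_\pm\int_0^\infty\Av{(v')^\pm\mathbf 1_{\{r>t\}}\int\big(w_t(z\mp te_N)-v(z)\big)K(z)\de z}\de t .
\end{equation}
The inner integrals are nondecreasing in $t$. They are positive for $t>0$, because $v'$ changes sign. Hence $\av{|v'|\mathbf 1_{\{r=\infty\}}}=0$. The same argument, applied to $-v$ and $W(-\,\cdot)$, treats the components of $\{v>v(x)\}$.

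By invariance, Sard's theorem and the area formula on lines, $P$-a.e.\ $v$ therefore has the following property.
\begin{itemize}
\item[$(*)$] For a.e.\ $(x',c)$, either $v(x',\cdot)$ omits the value $c$, or $c$ is a regular value whose preimage is unbounded above and below.
\end{itemize}

\emph{Step 3: decomposition into segments.} A \emph{hole} at $(x',c)$ is a segment $I=\{x'\}\times(y_1,y_2)$, where $(y_1,y_2)$ is a bounded component of $\{v(x',\cdot)<c\}$. We denote by $I^-$, $I^+$ and $I^0$ its lower endpoint, upper endpoint and midpoint. Let $\Nn=\Nn_v$ be the measure on segments obtained by counting the holes at $(x',c)$ and integrating in $\mathrm dx'\de c$.

By $(*)$ and the area formula, $(v')^\pm\de x$ is the image of $\Nn$ under $I\mapsto I^\pm$. By $(*)$ and the layer-cake formula,
\begin{align}
\big(\sup v(x',\cdot)-v(x)\big)\de x&=\int\Ha^1\llcorner J\ \de\Nn(J),\label{eq:cake1}\\
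\big(w_t(x\mp te_N)-v(x)\big)\de x&=\int\Ha^1\llcorner\big(J\cap B(J^\mp,2t)\big)\de\Nn(J).\label{eq:cake2}
\end{align}
For a function $\Phi(I,J)\ge0$ that is invariant under joint translations, put
\[
\Pi(\Phi):=\Av{\iint\mathbf 1_{[0,1)^N}(I^0)\,\Phi(I,J)\de\Nn(I)\de\Nn(J)} .
\]
Here $I^0$ may be replaced by $I^+$, $I^-$ or $J^0$. To see this, split the integral according to the unit lattice cube containing the new point, and use the invariance of $P$. In particular, $\Pi$ is symmetric in $I$ and $J$. We extend $\Pi$ by linearity to functions with $\Pi(|\Phi|)<\infty$.

Given a pair $(I,J)$, let $r,r'$ be the half-lengths, let $(z',d):=J^0-I^0$, and let $k(y):=K_l(z',y)$. The function $k$ is even, and nonincreasing on $(0,\infty)$. From \eqref{eq:lower}, \eqref{eq:cake2} and $K\ge K_l$ we get $\av\e\ge\Pi(\Phi_++\Phi_-)$, where
\[
\Phi_\pm:=\int_0^r\!\!\int_0^{2\min\{t,r'\}}k(\pm d-r-r'+y)\de y\de t=\frac12\int_{|r-r'|}^{r+r'}(\lambda+r-r')\,k(\lambda\mp d)\de\lambda .
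\]
Symmetrizing in $I$ and $J$ removes the term $r-r'$, so that
\begin{equation}\label{eq:Epairs}
\av\e\ge\Pi\Big(\frac12\int_{|r-r'|}^{r+r'}\lambda\big[k(\lambda-d)+k(\lambda+d)\big]\de\lambda\Big).
\end{equation}

\emph{Step 4: comparison with the stress.} The function $z_NK_l$ is integrable and odd in $z_N$. Hence $\av{M_{NN}}$ is the limit of
\[
\mathcal M_l:=\frac12\Av{v'\int v(z)\,z_NK_l(z)\de z},
\]
and in this integral we may subtract from $v$ any bounded function of $z'$. Put $h(y):=yk(y)$. Using \eqref{eq:cake1} and $v'=(v')^+-(v')^-$, we obtain
\begin{align*}
\mathcal M_l&=\Pi\Big(\frac12\int_{d-r'}^{d+r'}\big[h(y+r)-h(y-r)\big]\de y\Big)\\
&=\Pi\Big(\frac12\int_{|r-r'|}^{r+r'}\big[(\lambda+d)k(\lambda+d)+(\lambda-d)k(\lambda-d)\big]\de\lambda\Big).
\end{align*}
The integrals converge absolutely: with $|h|$ in place of $\pm h$, the first line is at most $\av{|v'|}\int|z|K_l$. Subtracting from \eqref{eq:Epairs}, we conclude that
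\begin{equation}\label{eq:steiner}
\av\e-\mathcal M_l\ge\Pi\Big(\frac d2\int_{|r-r'|}^{r+r'}\big[k(\lambda-d)-k(\lambda+d)\big]\de\lambda\Big).
\end{equation}
The argument of $\Pi$ is nonnegative. If $z'\ne0$ and $d\ne0$, it is positive and independent of $l$ for large $l$. Such pairs have positive measure. Indeed, $\Nn_v\ne0$ for $P$-a.e.\ $v$, and by $(*)$ almost every $(x',c)$ with one hole has infinitely many holes, with distinct midpoints. Letting $l\to\infty$ in \eqref{eq:steiner}, we get $\av{S_{NN}}>0$ by Fatou's lemma.
\end{proof}

\subsection{Convergence to integral varifolds}

We can now state the static result. Along a sequence $(u_n,\eps_n)$ we write $F_n$ for $F_{\eps_n}$.

\begin{theorem}\label{thm:static}
Let $\eps_n\to0$, and let $u_n:\T\to[-1,1]$ satisfy $u_n(\eps_n\,\cdot)\in\Y$ and
\[
\sup_n\big(E_{\eps_n}(u_n)+\D_{\eps_n}(u_n)\big)<\infty .
\]
Assume that $\mu_n:=\e_n\de x\weak\mu$. Then the following hold.
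\begin{enumerate}
\item[(i)] (integrality) $\mu=\sigma\vartheta\,\Ha^{N-1}\llcorner\Gamma$, where $\Gamma$ is countably rectifiable and $\vartheta$ is integer-valued.
\item[(ii)] (layer structure) If $F$ is dominated and $\overline F$ is even, then $F_n\de x\weak\overline F(\nu)\mu$, where $\nu$ is the normal to $\Gamma$. In particular,
\[
S_n\de x\weak(\Id-\nu\otimes\nu)\mu,\qquad\eps_n|\nabla u_n|^2\de x\weak\frac\mu\m,\qquad|\nabla u_n|\de x\weak\frac{2\mu}\sigma .
\]
\item[(iii)] (curvature bound) $\mu$ has a mean curvature $H$, and $\m\int|H|^2\de\mu\le\liminf_n\D_{\eps_n}(u_n)$.
\end{enumerate}
In particular, if $u_n:\T\to[-1,1]$ are critical points of $E_{\eps_n}$ with bounded energy, every limit of $\mu_n/\sigma$ is the weight of a stationary integral varifold.
\end{theorem}

The proof occupies the rest of the section.

\subsubsection{Two-scale compactness}

We shall need blow-ups with a normalized mass. Let $U$ be open, $\eps_n\to0$, $u_n(\eps_n\,\cdot)\in\Y$ and $\alpha_n>0$. We say that $(u_n,\eps_n,\alpha_n)$ is \emph{admissible} in $U$ if there are $R_n$ with $\eps_nR_n\to0$ such that
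\[
\int_A\big(\e_n+|\dv S_n|\big)=O(\alpha_n),\qquad\int_AB_n^{R_n}=o(\alpha_n)\qquad\text{for all }A\Subset U .
\]
By \eqref{eq:global}, the sequence in Theorem \ref{thm:static} is admissible, with $\alpha_n=1$ and $R_n=\eps_n^{-1/2}$. For an admissible sequence, the inequality $\chi\le C\e$ and the tail bound for $\omega$ give
\begin{equation}\label{eq:tight}
\limsup_n\frac1{\alpha_n}\int_AB_n^R\le C(A)(1+R)^{-\gamma}\qquad\text{for all }R\ge0 .
\end{equation}

\begin{lemma}\label{lem:twoscale}
Let $(u_n,\eps_n,\alpha_n)$ be admissible in $U$. Along a subsequence, there are a Radon measure $\mu$ on $U$ and patterns $P_x$, with $\av\e_x=1$ for $\mu$-a.e.\ $x$, such that
\[
\alpha_n^{-1}F_n\de x\weak\av F_x\,\mu\qquad\text{for every dominated }F .
\]
Moreover, $\dv(\av S_x\mu)$ is a Radon measure.
\end{lemma}

\begin{proof}
Push $\alpha_n^{-1}\e_n\de x$ forward under $x\mapsto(x,u_n(x+\eps_n\,\cdot))$. A subsequence converges to a measure $\mu\otimes Q_x$ on $U\times\Y$, where the $Q_x$ are probabilities. If $F$ is dominated, then $|F|\le CB^R$ on $\Oo_R$. Taking $F=\e$ and using \eqref{eq:tight}, we get $Q_x(\{\pm1\})=0$ for $\mu$-a.e.\ $x$. Set $P_x:=Q_x/\e$.

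If $F$ is continuous and vanishes near $\pm1$, then $F/\e$ is continuous and the convergence follows. It extends to dominated $F$ by a cut-off supported in $\Oo_R$, again by \eqref{eq:tight}.

If $F$ vanishes near $\pm1$, so does $v\mapsto F(v(z+\cdot))$. The two corresponding densities differ by a translation by $\eps_nz$, so they have the same limit. Using countably many $F$ and $z$, we see that $P_x$ is invariant for $\mu$-a.e.\ $x$. Since $|g|\le B^{R_n}$, we have $\av{|g|}_x=0$, so $P_x$ is concentrated on solutions. The last claim follows from the bound on $\dv S_n$.
\end{proof}

By Theorem \ref{thm:stress}, the field $\av S_x$ is nonnegative. It is also symmetric, and bounded by a constant $C(N,s,W)$.

\subsubsection{Flat sequences}

An admissible sequence in $B(0,3)$, converging as in Lemma \ref{lem:twoscale}, is called \emph{flat} if
\[
\int_{B(0,3)}|\dv S_n|=o(\alpha_n),\qquad\av{S_{NN}}_x=0\quad\mu\text{-a.e.},\qquad\mu\big(\overline{B(0,1)}\big)>0 .
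\]

\begin{lemma}\label{lem:flat}
There is no flat sequence with $\alpha_n\to0$. If a flat sequence has $\alpha_n=1$ and $\mu=\theta\Ha^{N-1}\llcorner\{x_N=0\}$ for a constant $\theta$, then $\theta\in\sigma\mathbb N$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:stress}, $P_x$ is concentrated on the compact set $\mathscr Q:=\{q_{\pm e_N,a}:a\in\R\}\cup\{\pm1\}$. Hence $F_n/\alpha_n\to0$ in $L^1_{\rm loc}$ for every dominated $F$ that vanishes on $\mathscr Q$. This applies to $M_{ij}$ with $i<N$, and to $\mathsf d:=\e\,\dist(\cdot,\mathscr Q)$.

\emph{Step 1: constancy.} Take $\varphi\in C^\infty_c(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Set
\[
\theta_n(x'):=\frac1{\alpha_n}\int\varphi(x_N)\,\e_n(x',x_N)\de x_N .
\]
Since $\nabla\e_n=\dv M_n+\dv S_n$, we have $\nabla\theta_n=\dv T_n+f_n$, with $T_n,f_n\to0$ in $L^1(B'_2)$. Thus the weak limit of $\theta_n$ is a constant $\theta$. It is positive, because $\mu(\overline{B(0,1)})>0$.

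For $\zeta\in C^\infty_c(B'_2)$ we can write $\nabla(\zeta(\theta_n-\theta))=\dv(\zeta T_n)+h_n$, where $h_n$ is bounded in $L^1$ and tends to zero as a distribution. Hence
\[
\zeta(\theta_n-\theta)=\Delta^{-1}\dv\dv(\zeta T_n)+\Delta^{-1}\dv h_n .
\]
The first term tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals. The second is a convolution with a locally integrable kernel, so it tends to zero in $L^1_{\rm loc}$. Therefore $\theta_n\to\theta$ in measure in $B_1'$.

\emph{Step 2: the case $\alpha_n\to0$.} Fix $R$. Let $Y_n$ be the set of $x'\in B_1'$ such that $u_n(x+\eps_n\,\cdot)\notin\Oo_R$ for some $|x_N|<2$. By compactness, $\e\ge c(R)$ outside $\Oo_{R+1}$. So the line above each $x'\in Y_n$ carries energy at least $c(R)$, and $|Y_n|\le C(R)\alpha_n\to0$. On the other hand, \eqref{eq:tight} gives $\limsup_n\int_{B_1'\setminus Y_n}\theta_n\le CR^{-\gamma}$. Thus $\theta\le CR^{-\gamma}$ for all $R$, a contradiction.

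\emph{Step 3: the case $\alpha_n=1$.} Fix $R$. By Step 1, \eqref{eq:tight} and Chebyshev's inequality, there are points $x_n'\in B_1'$ with $\theta_n(x'_n)\to\theta$ and such that, along the line above $x_n'$,
\[
\int_{|x_N|<2}\mathsf d_n+\int_{1/2<|x_N|<2}\e_n\to0,\qquad\int_{|x_N|<2}B^R_n\le CR^{-\gamma}.
\]
By the first relation, if $|y_n|\le\frac32$, every limit of $u_n((x_n',y_n)+\eps_n\,\cdot)$ belongs to $\mathscr Q$. Such a limit equals $\pm1$ if also $|y_n|\ge\frac34$.

Consequently, the zeros of $u_n(x'_n,\cdot)$ in $[-\frac32,\frac32]$ eventually lie in $(-\frac34,\frac34)$, and around each of them the limit is $q_{\pm e_N,0}$. Their mutual distances are therefore much larger than $\eps_n$. Each of them carries energy at least $\sigma/2$, so we may assume that their number $k$ is constant.

Let $R'$ be so large that $q_{\pm e_N,a}\in\Oo_R$ for $|a|\ge R'$. For large $n$, the rescaled function belongs to $\Oo_R$ at all points of $[-1,1]$ at distance at least $R'\eps_n$ from the zeros. Hence
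\[
\Big|\theta-k\int_{-R'}^{R'}\e(q_{e_N,a})\de a\Big|\le CR^{-\gamma}.
\]
Letting $R'\to\infty$, we get $\dist(\theta,\sigma\mathbb Z)\le CR^{-\gamma}$. Since $R$ is arbitrary, the proof is complete.
\end{proof}

\subsubsection{Proof of the lower density bound}

We first show that a small density forces the stress to be elliptic.

\begin{lemma}\label{lem:ell}
There is $c=c(N,s,W)>0$ such that $\av S_x\ge c\,\Id$ holds $\mu$-a.e.\ for every limit of an admissible sequence with $\alpha_n\to0$.
\end{lemma}

\begin{proof}
Suppose not. Then for every $j$ there is such a sequence for which the least eigenvalue of $\av S_x$ is smaller than $1/j$ on a set of positive $\mu$-measure. We may assume that $\alpha_n^{-1}|\dv S_n|\weak\lambda$.

At $\mu$-a.e.\ $x$, the ratios $\lambda(B(x,r))/\mu(B(x,r))$ and $r^N/\mu(B(x,r))$ stay bounded as $r\to0$, and $x$ is a Lebesgue point of $\av S$. We can therefore find $x$, $r$ and a direction, which we rotate to $e_N$, such that the ball $B:=B(x,4r)$ is compactly contained in $U$, has $(\mu+\lambda)$-null boundary, and
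\[
\mu(B)\le5^N\mu(B(x,r)),\qquad r\lambda(B)+\int_B\av{S_{NN}}_y\de\mu(y)\le\frac2j\,\mu(B).
\]
Consider $u_n(x+r\,\cdot)$, with parameter $\eps_n/r$ and normalization $\alpha_nr^{1-N}\mu(B)$, and choose $n=n(j)$ large. As $j\to\infty$, we obtain a sequence that is admissible in $B(0,4)$ and whose normalization tends to zero. After normalization, its energy in $B(0,1)$ is bounded below, and the divergence of its stress tends to zero in $L^1$. We can also arrange that the normalized integral of $\zeta S_{NN}$ tends to zero, for a fixed cut-off $\zeta\in C_c(B(0,4);[0,1])$ equal to $1$ on $B(0,3)$.

Since limit stresses are nonnegative, a subsequence is flat. This contradicts Lemma \ref{lem:flat}.
\end{proof}

For $u(\eps\,\cdot)\in\Y$ and $r>0$, let $\beta_r:=B_\eps^{\sqrt{r/\eps}}+r|\dv S_\eps|$, and define the scale-invariant quantities
\[
\Theta(x,r):=r^{1-N}\int_{B(x,r)}\e_\eps,\qquad\Xi(x,r):=r^{1-N}\int_{B(x,r)}\beta_r .
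\]

\begin{lemma}[decay]\label{lem:decay}
There are $\rho\in(0,\frac16)$, $\delta>0$ and $C$, depending only on $N$, $s$ and $W$, with the following property. If $\eps\le\delta r$ and $\Theta(x,r)\le\delta$, then
\[
\fint_{B(x,r/2)}\Theta(y,\rho r)^p\de y\le\frac\rho4\,\Theta(x,r)^p+C\,\Xi(x,r)^p .
\]
\end{lemma}

\begin{proof}
By scaling we take $x=0$ and $r=1$. Fix $\rho$, and suppose that the claim fails with $\delta=1/n$ and $C=n$, for every $n$. Let $\alpha_n:=\Theta(0,1)$, so that $\alpha_n\to0$. The left-hand side is at most $C(\rho)\alpha_n^p$. Hence $\alpha_n>0$ and $\Xi(0,1)=o(\alpha_n)$.

The sequence is thus admissible in $B(0,1)$. Its limit satisfies $\mu(B(0,1))\le1$ and $\dv(\av S_x\mu)=0$. We apply Theorem \ref{thm:serre} to $\av S$ times a cut-off. By Lemma \ref{lem:ell}, $\mu$ has a density in $L^p(B(0,\frac34))$, of norm at most $C(N,s,W)$. Dividing by $\alpha_n^p$, passing to the limit and using Jensen's inequality, we obtain
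\[
\frac\rho4\le\fint_{B(0,1/2)}\big(\rho^{1-N}\mu(B(y,\rho))\big)^p\de y\le C(N,s,W)\,\rho^p .
\]
This is false if $\rho$ is small enough.
\end{proof}

\begin{proposition}\label{prop:density}
In the setting of Theorem \ref{thm:static}, $\limsup_{r\to0}r^{1-N}\mu(B(x,r))>0$ for $\mu$-a.e.\ $x$.
\end{proposition}

\begin{proof}
We work with $u=u_n$ and $\eps=\eps_n$. Fix a small $\tau>0$, chosen below. We call $x$ \emph{good at scale} $r$ if
\[
\Theta(x,2r)<\tau\qquad\text{and}\qquad\int_{B(x,2r)}\beta_r\le\tau\,\mu_n(B(x,r/2)).
\]
Fix an open set $A_0\subset\T$, a small $r_0>0$ and $\Lambda\ge1/\delta$. Put $r_j:=\rho^jr_0$, and let $J$ be the last index with $r_J\ge\Lambda\eps$. Let $A_j$ be the set of points of $A_0$ that are good at the scales $r_0,\dots,r_{j-1}$, and set
\[
Z_j:=\frac1{r_j}\int_{A_j+B(0,3r_j)}\Theta(y,r_j)^p\de y .
\]

\emph{Step 1: $Z_{j+1}\le\frac12Z_j$ for $j<J$.} Write $r=r_j$ and $U:=A_{j+1}+B(0,r)$. Let $y\in U$, and choose $x\in A_{j+1}$ with $|x-y|<r$. If $\tau$ is small, then $\Theta(y,r)\le2^{N-1}\tau\le\delta$. Moreover, $\Xi(y,r)\le\tau\,\Theta(y',r)$ for every $y'$ in $B(x,r/2)$, which is a subset of $U\cap B(y,2r)$. Averaging in $y'$ and integrating in $y$, we get
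\[
\int_U\Xi(y,r)^p\de y\le C\tau^p\int_U\Theta(y,r)^p\de y .
\]
Since $3\rho<\frac12$, Fubini's theorem and Lemma \ref{lem:decay} give
\[
Z_{j+1}\le\frac1{\rho r}\int_U\fint_{B(y,r/2)}\Theta(y',\rho r)^p\de y'\de y\le\Big(\frac14+C\tau^p\Big)Z_j .
\]
We now fix $\tau$ so that $C\tau^p\le\frac14$.

\emph{Step 2: the mass that is discarded.} By Fubini's theorem and Jensen's inequality, $\Theta(x,2r)^p\le C\fint_{B(x,3r)}\Theta(y,r)^p\de y$. A covering by balls of radius $2r_j$ with bounded overlap therefore yields
\begin{equation}\label{eq:cover}
\mu_n\big(\{x\in A_j:\Theta(x,2r_j)\ge t\}\big)\le Ct^{1-p}Z_j\qquad\text{for all }t>0 .
\end{equation}
Similarly, a covering by balls of radius $r_j/2$ and \eqref{eq:global} show that the points violating the second condition at scale $r_j$ have $\mu_n$-measure at most
\[
\frac C\tau\int_{\T}\beta_{r_j}\le C\big(\eps^{1/4}+(\eps/r_j)^{\gamma/2}+r_j\big).
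\]
We sum over $j<J$. Since $J\le C|\log\eps|$, we obtain, as $n\to\infty$,
\[
\mu_n(A_0\setminus A_J)\le C\big(Z_0+r_0+\Lambda^{-\gamma/2}\big)+o(1).
\]

\emph{Step 3: conclusion.} By \eqref{eq:global}, the points $x$ with $u(x+\eps\,\cdot)\in\Oo_\Lambda$ have $\mu_n$-measure at most $C\Lambda^{-\gamma}+o(1)$. Any other point lies within distance $r_J$ of $\{|u|\le a_0\}$. By the gradient bound, it satisfies $\Theta(x,2r_J)\ge c(\Lambda)$. Since $Z_J\le2^{-J}Z_0\to0$, estimate \eqref{eq:cover} gives $\mu_n(A_J)\le C\Lambda^{-\gamma}+o(1)$. Letting $n\to\infty$ and then $\Lambda\to\infty$, we arrive at
\begin{equation}\label{eq:iso}
\mu(A_0)\le\frac C{r_0}\int_{A_0+B(0,3r_0)}\Big(\frac{\mu(B(y,r_0))}{r_0^{N-1}}\Big)^p\de y+Cr_0 .
\end{equation}

Let $A$ be a compact set on which $r^{1-N}\mu(B(x,r))\to0$ uniformly, and take $A_0:=A+B(0,r_0)$. Since $r_0^{-N}\int_{\T}\mu(B(y,r_0))\de y=C\mu(\T)$, the right-hand side of \eqref{eq:iso} tends to zero with $r_0$. Hence $\mu(A)=0$, and Egorov's theorem concludes the proof.
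\end{proof}

\subsubsection{Proof of rectifiability and integrality}

\begin{proof}[Proof of Theorem \ref{thm:static}]
We apply Lemma \ref{lem:twoscale} to an arbitrary subsequence. By Proposition \ref{prop:density}, $\mu$ is singular with respect to the Lebesgue measure. Theorem \ref{thm:serre}, applied with cut-offs, then gives $\det\av S_x=0$ for $\mu$-a.e.\ $x$. By Theorem \ref{thm:stress}, $P_x$ is concentrated on the layers $q_{\pm\nu(x),a}$ for some unit vector $\nu(x)$.

By invariance, $P_x$ is a multiple of $\mathrm da$ on each of these two families. Since $\av\e_x=1$, we get $\av F_x=\overline F(\nu(x))$ whenever $\overline F$ is even. In particular $\av S_x=\Id-\nu\otimes\nu$. By Theorem \ref{thm:allard}, $\mu=\theta\Ha^{N-1}\llcorner\Gamma$ and $\nu$ is normal to $\Gamma$. The limits are thus determined by $\mu$, and (ii) holds for the whole sequence.

To prove (i), let $\lambda$ be a limit of $|\dv S_n|\de x$. At $\mu$-a.e.\ $x$, the measure $\mu$ has an approximate tangent plane with multiplicity $\theta(x)$, the point $x$ is a Lebesgue point of $\nu\otimes\nu$, and $\lambda(B(x,r))=O(r^{N-1})$. Rotate $\nu(x)$ to $e_N$. Take $r_j\to0$ and $n(j)$ large. Then $u_{n(j)}(x+r_j\,\cdot)$ has a flat subsequence with normalization $1$ and limit $\theta(x)\Ha^{N-1}\llcorner\{x_N=0\}$. By Lemma \ref{lem:flat}, $\theta(x)\in\sigma\mathbb N$.

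Finally, \eqref{eq:div} gives, for every smooth vector field $X$,
\[
\Big|\int S_n:\nabla X\Big|^2\le\D_{\eps_n}(u_n)\int\eps_n|\nabla u_n|^2|X|^2 .
\]
Claim (iii) follows from (ii) and the Riesz representation theorem.
\end{proof}

\section{Convergence of the gradient flows}\label{sec:flows}

In this section $\eps_n\to0$, and $u_n$ solves \eqref{eq:flow} on $\T$ with $\eps=\eps_n$. We only assume that
\begin{equation}\label{eq:data}
|u_n(0)|\le1,\qquad\sup_nE_{\eps_n}(u_n(0))<\infty .
\end{equation}
We write $\mu^n_t:=\e_n(t)\de x$ and $\D_n(t):=\D_{\eps_n}(u_n(t))=\eps_n\|\partial_tu_n(t)\|_2^2$. By \eqref{eq:diss}, $\D_n$ is bounded in $L^1(0,\infty)$. We often drop the index $n$ in computations.

\subsection{Local energy balance and compactness}

For smooth $\zeta=\zeta(t,x)$, differentiating in time and symmetrizing the double integral gives
\begin{equation}\label{eq:balance}
\frac{\mathrm d}{\mathrm dt}\int\zeta\de\mu^n_t=\int\partial_t\zeta\de\mu_t^n-\int\zeta\,\eps|\partial_tu|^2\de x-\mathcal T_n(\zeta),
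\end{equation}
where the \emph{energy flux} is
\[
\mathcal T_n(\zeta):=\frac1{2\eps}\int_{\T}\partial_tu(x)\int_{\R^N}\big(u(x+\eps z)-u(x)\big)\big(\zeta(x+\eps z)-\zeta(x)\big)K(z)\de z\de x .
\]

\begin{lemma}\label{lem:L1}
For all $0\le t_1<t_2$,
\[
\int_{t_1}^{t_2}\|\partial_tu_n\|_1\de t\le C\big(\sqrt{t_2-t_1}+\sqrt{\eps_n}\big),\qquad\int_{t_1}^{t_2}|\mathcal T_n(\zeta)|\de t\le C\|\nabla\zeta\|_\infty\big(\sqrt{t_2-t_1}+\sqrt{\eps_n}\big).
\]
\end{lemma}

\begin{proof}
The time derivative solves
\begin{equation}\label{eq:lin}
\eps^2\partial_{tt}u+\big(\eps^{2s}L+W''(u)\big)\partial_tu=0 .
\end{equation}
We multiply by $\sgn\partial_tu$ and integrate. Since $|\{|u|<a_0\}|\le C\eps$, we obtain
\[
\eps^2\frac{\mathrm d}{\mathrm dt}\|\partial_tu\|_1+\kappa\|\partial_tu\|_1\le C\int_{\{|u|<a_0\}}|\partial_tu|\de x\le C\sqrt{\D_n}.
\]
By \eqref{eq:diss}, $\int_{t_1}^{t_1+\eps^2}\|\partial_tu\|_1\de t\le C\sqrt\eps$. So $\eps^2\|\partial_tu\|_1\le C\sqrt\eps$ at some time in $(t_1,t_1+\eps^2)$. Integrating from that time proves the first estimate.

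For the second, we split the flux at $|z|=1$ and use the Cauchy--Schwarz inequality on the inner part. This gives $|\mathcal T_n(\zeta)|\le C\|\nabla\zeta\|_\infty(\sqrt{\D_n}+\|\partial_tu\|_1)$.
\end{proof}

By \eqref{eq:balance} and Lemma \ref{lem:L1}, the functions $t\mapsto\int\zeta\de\mu^n_t$ have locally equibounded variation. By Helly's theorem we may pass to a subsequence, fixed from now on, such that $\mu_t^n\weak\mu_t$ for every $t\ge0$. By Fatou's lemma, $\liminf_n\D_n(t)<\infty$ for a.e.\ $t$. For these $t>0$, estimate \eqref{eq:reg} and Theorem \ref{thm:static} show that $\mu_t/\sigma$ is integral. We denote its normal by $\nu$.

Fix $0\le t_1<t_2$. Below, integrals involving $u_n$ and marked by $\iint$ are taken over $(\max\{t_1,\eps_n^2\},t_2)\times\T$, and their limits over $(t_1,t_2)\times\T$.

\begin{lemma}\label{lem:time}
Let $F$ be dominated with $\overline F$ even, and let $\zeta$ be continuous. Then
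\begin{equation}\label{eq:time}
\iint\zeta F_n\de x\de t\to\iint\zeta\,\overline F(\nu)\de\mu_t\de t .
\end{equation}
Moreover, there is $H\in L^2(\mathrm d\mu_t\de t)$ such that $H(t,\cdot)$ is the mean curvature of $\mu_t$ for a.e.\ $t$, and for all smooth $X$
\begin{equation}\label{eq:H}
-\iint\eps_n\partial_tu_n\,\nabla u_n\cdot X\de x\de t\to\iint H\cdot X\de\mu_t\de t .
\end{equation}
\end{lemma}

\begin{proof}
Let $d_n(t)$ be the difference of the two space integrals in \eqref{eq:time}. By \eqref{eq:global}, $|d_n|\le C(1+\eps_n^{1/4}\D_n)$. For fixed $\Lambda$, Theorem \ref{thm:static}(ii) gives $d_n\mathbf 1_{\{\D_n\le\Lambda\}}\to0$ almost everywhere. The set $\{\D_n>\Lambda\}$ has measure at most $C/\Lambda$. This proves \eqref{eq:time}.

By \eqref{eq:div}, $\dv S_n=-\eps_n\partial_tu_n\nabla u_n$. Applying \eqref{eq:time} to $S$ and to $|\nabla v|^2$, we see that the left-hand side of \eqref{eq:H} tends to $-\iint(\Id-\nu\otimes\nu):\nabla X\de\mu_t\de t$, and that this limit is bounded by $C\|X\|_{L^2(\mathrm d\mu_t\mathrm dt)}$. The constant is independent of $t_1$ and $t_2$. The Riesz representation theorem provides $H$.
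\end{proof}

\subsection{The limit of the energy flux}

In the local case, the flux is a multiple of $\eps\,\partial_tu\nabla u$. Here this is true only in the limit, and a corrector is needed.

\begin{proposition}\label{prop:flux}
For every smooth $\zeta$,
\[
\int_{t_1}^{t_2}\mathcal T_n(\zeta)\de t\to-\m\iint H\cdot\nabla\zeta\de\mu_t\de t .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:L1}, the times $t\le\eps_n^2$ can be ignored. We write $F[u]:=\eps F_\eps$. For $R\ge1$ put
\[
j^R(v):=\frac12\int_{B(0,R)}\big(v(z)-v(0)\big)\,z\,K(z)\de z,
\]
so that $|j^R|^2\le C(R)\e$. Taylor's formula for $\zeta$ gives
\begin{equation}\label{eq:trunc}
\Big|\mathcal T_n(\zeta)-\int\partial_tu\;j^R[u]\cdot\nabla\zeta\de x\Big|\le\big(CR^{-\gamma}+C(R)\eps\big)\|\partial_tu\|_1 .
\end{equation}
On layers, $j^R(q_{\nu,a})=\hat\jmath_R(a)\,\nu$ with $\hat\jmath_R\in L^2(\R)$. By Fubini's theorem and \eqref{eq:layerstress}, $\int\hat\jmath_R\,q'$ tends to $\int\nu\cdot M(q_{\nu,a})\nu\de a=\sigma$ as $R\to\infty$. Thus
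\[
\m_R:=\frac{\int\hat\jmath_R\,q'}{\int(q')^2}\longrightarrow\m .
\]

The operator $\mathscr L:=(-\partial^2)^s+W''(q)$ is self-adjoint in $L^2(\R)$, with core $C_c^\infty(\R)$, and $\mathscr Lq'=0$. Step 1 of the proof of Theorem \ref{thm:stress}, with integration over $\R$ in place of $P$, shows that no element of $\ker\mathscr L$ changes sign. So $\ker\mathscr L=\R q'$, and $\mathscr L(C_c^\infty)$ is dense in the orthogonal complement of $q'$. Given $\eta>0$, we may thus choose $\phi\in C^\infty_c(\R)$ with
\[
\|\hat\jmath_R-\m_Rq'-\mathscr L\phi\|_{L^2(\R)}\le\eta .
\]
Write $\phi=\psi(q)q'$ with $\psi\in C_c^\infty(-1,1)$, and define
\[
\Psi:=\psi(v)\nabla v,\qquad Z:=j^R-\m_R\nabla v-(L+W''(v))\Psi .
\]
We have $|\Psi|+|\nabla\Psi|+|\nabla^2\Psi|\le C\e$, and hence $|L\Psi|\le C\mathcal A\e$. Therefore $|Z|^2$ is dominated. Its average $\overline{|Z|^2}$ is a constant not larger than $\eta^2/\sigma$. By \eqref{eq:diss} and \eqref{eq:time},
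\begin{equation}\label{eq:Z}
\limsup_n\Big|\iint\partial_tu\;Z[u]\cdot\nabla\zeta\Big|\le C\eta,
\end{equation}
with $C$ independent of $R$ and $\phi$.

We claim that the corrector does not contribute. The commutator of $\eps^{2s}L$ with multiplication by $\nabla\zeta$, applied to $\Psi[u]$, is uniformly $O(\eps)$. Using Lemma \ref{lem:L1} and \eqref{eq:lin}, we get
\[
\iint\partial_tu\,\nabla\zeta\cdot\big(\eps^{2s}L+W''(u)\big)\Psi[u]=-\eps^2\iint\partial_{tt}u\;\nabla\zeta\cdot\Psi[u]+O(\eps).
\]
We integrate by parts in time. The boundary terms and the term with $\partial_t\nabla\zeta$ are $O(\eps)$, because $\eps^2|\partial_tu|\le C$ and $\|\Psi[u]\|_1\le C\eps$. The remaining term is
\[
\eps^3\iint\nabla\zeta\cdot\Big(\psi'(u)|\partial_tu|^2\nabla u+\frac12\psi(u)\nabla|\partial_tu|^2\Big).
\]
After an integration by parts in space, it is bounded by $C\eps^2\iint|\partial_tu|^2=O(\eps)$. This proves the claim.

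Combining the claim with \eqref{eq:H}, \eqref{eq:trunc} and \eqref{eq:Z}, we obtain
\[
\limsup_n\Big|\int_{t_1}^{t_2}\mathcal T_n(\zeta)\de t+\m_R\iint H\cdot\nabla\zeta\de\mu_t\de t\Big|\le C(\eta+R^{-\gamma}).
\]
We conclude by letting $\eta\to0$ and $R\to\infty$.
\end{proof}

\subsection{Convergence of the $E_\eps$ gradient flows to a Brakke flow}

We can now prove the main dynamic result.

\begin{theorem}\label{thm:flow}
Let $N\ge2$, $s\in(\frac12,1)$ and $\eps_n\to0$. Let $u_n$ be solutions of \eqref{eq:flow} on $\T$ that satisfy \eqref{eq:data}. Then, along a subsequence, $\mu_t^n\weak\mu_t$ and $u_n(t)\to u_\infty(t)$ in $L^1(\T)$ for every $t\ge0$, and the following hold.
\begin{enumerate}
\item[(i)] (integrality) For a.e.\ $t$, the measure $\mu_t/\sigma$ is the weight of an integral $(N-1)$-varifold. Its mean curvature $H$ belongs to $L^2(\mathrm d\mu_t\de t)$.
\item[(ii)] (Brakke's inequality) For all $0\le t_1<t_2$ and all smooth $\zeta\ge0$,
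\[
\int\zeta(t_2)\de\mu_{t_2}-\int\zeta(t_1)\de\mu_{t_1}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\zeta+\m H\cdot\nabla\zeta-\m\,\zeta|H|^2\big)\de\mu_t\de t .
\]
\item[(iii)] (motion of the phases) The function $u_\infty$ takes values in $\{\pm1\}$. It is $\frac12$-H\"older continuous from $[0,\infty)$ to $L^1(\T)$ and belongs to $BV_{\rm loc}((0,\infty)\times\T)$. Moreover, $\frac\sigma2|\nabla u_\infty(t)|\le\mu_t$ for a.e.\ $t$, and, in the sense of measures,
\[
\partial_tu_\infty+\m H\cdot\nabla u_\infty=0 .
\]
\end{enumerate}
In particular, $t\mapsto\sigma^{-1}\mu_{t/\m}$ is an integral Brakke flow.
\end{theorem}

\begin{proof}
The convergence of $\mu_t^n$ and claim (i) have already been proved. For every smooth vector field $X$,
\[
\eps|\partial_tu|^2\ge-2\m\,\eps\,\partial_tu\,\nabla u\cdot X-\m^2\eps|\nabla u|^2|X|^2 .
\]
By Lemma \ref{lem:time}, it follows that
\[
\liminf_n\iint\zeta\,\eps_n|\partial_tu_n|^2\ge\m\iint\zeta\,\big(2H\cdot X-|X|^2\big)\de\mu_t\de t .
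\]
We let $X\to H$ in $L^2(\mathrm d\mu_t\de t)$. Then (ii) follows from \eqref{eq:balance} and Proposition \ref{prop:flux}.

By \eqref{eq:global} and Lemma \ref{lem:L1}, the sequence $u_n$ is bounded in $BV_{\rm loc}((0,\infty)\times\T)$, and
\[
\|u_n(t_2)-u_n(t_1)\|_1\le C\big(\sqrt{t_2-t_1}+\sqrt{\eps_n}\big).
\]
This gives a subsequence that converges at every time, and the stated regularity of $u_\infty$. The energy bound gives $|u_\infty|=1$, and Theorem \ref{thm:static}(ii) gives $\frac\sigma2|\nabla u_\infty(t)|\le\mu_t$ for a.e.\ $t$.

Let $\bar\mu:=\mathrm d\mu_t\de t$. Choose $f$ with $f(\pm1)=\pm1$ and $f'\in C^\infty_c(-1,1)$. Then $f(u_n)\to u_\infty$, and for $t\ge\eps_n^2$
\[
|\nabla f(u_n)|\le C\e_n,\qquad|\partial_tf(u_n)|\le C\,\e_n^{1/2}\big(\eps_n|\partial_tu_n|^2\big)^{1/2}.
\]
Hence the space-time derivative $Du_\infty$ is absolutely continuous with respect to $\bar\mu$.

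By (ii), the space-time divergence of $(1,\m H)\bar\mu$ is a nonpositive distribution, and thus a Radon measure. Let $h=h(t,x)$ be of class $C^1$, and let $\zeta$ be a test function. We test this divergence with $\zeta\,\delta\arctan(h/\delta)$ and let $\delta\to0$. This shows that
\[
\partial_th+\m H\cdot\nabla h=0\qquad\bar\mu\text{-a.e.\ on }\{h=0\}.
\]
By De Giorgi's structure theorem, $Du_\infty$ is concentrated on countably many $C^1$ hypersurfaces and is normal to them. Therefore $(1,\m H)\cdot Du_\infty=0$, which completes the proof of (iii).
\end{proof}

\end{document}
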